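# Lifting Homomorphisms from $C(X)$ to the Calkin Algebra: Dimension and Purity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown, Douglas and Fillmore determined when an injective homomorphism from $C(X)$ to the Calkin algebra lifts. Enders and Shulman studied the spaces for which *every* homomorphism lifts, under restrictions on the dimension of $X$. We identify all such spaces.

> **Theorem.** Let $X$ be a compact metrizable space. Every $*$-homomorphism from $C(X)$ to the Calkin algebra lifts if and only if $\dim X\le 2$, $H^2(X)=0$, $\operatorname{Hom}(H^1(X),\mathbb Z)=0$, and $\operatorname{Hom}(H^2(X,A),\mathbb Z)=0$ for every closed $A\subseteq X$.

Finite dimension is a conclusion here, and it comes from the vanishing of the fourth stable stem. We show by example that dimension two occurs. If lifting is weakened to quasidiagonality, then every dimension occurs. As a by-product, cell-like maps cannot raise the dimension of a two-dimensional compact ANR.

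## 1. Introduction: Lifting and Dimension

Let $\mathcal H$ be a separable infinite-dimensional Hilbert space and let $\mathcal Q=\mathcal L(\mathcal H)/\mathcal K$ be the Calkin algebra. We call a compactum $X$ *liftable* if every $*$-homomorphism $C(X)\to\mathcal Q$ lifts to a $*$-homomorphism $C(X)\to\mathcal L(\mathcal H)$. For $X\subseteq\mathbb R^N$ this is a statement about operators. It says that any $N$ self-adjoint operators with compact commutators and joint essential spectrum contained in $X$ are compact perturbations of commuting self-adjoint operators.

L. G. Brown, R. G. Douglas and P. A. Fillmore [3, 4] classified the injective homomorphisms by means of their group $\mathcal Ext(X)$. Their theorem implies that a plane compactum is liftable precisely when it has empty interior and connected complement.

D. Enders and T. Shulman [9] took up the general problem in their work on almost commuting matrices. They related it to the condition
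$$
\dim X\le 1\quad\text{and}\quad \operatorname{Hom}(H^1(X),\mathbb Z)=0. \tag{$*$}
$$
This condition is sufficient, and it is necessary among spaces of dimension at most one. Their dimension-theoretic arguments presuppose that $X$ is finite-dimensional. That hypothesis is a serious one. A. N. Dranishnikov [6] constructed infinite-dimensional compacta of finite cohomological dimension, and J. Dydak and J. Walsh [8] constructed some of cohomological dimension two. Since liftability is governed by $K$-theory, one might expect infinite-dimensional liftable spaces to exist.

We show that there are none, and that $(*)$ is nevertheless not necessary. We use the following known facts.

**1.1.** For a nonempty compactum $Y$, the group $\mathcal Ext(Y)$ consists of the unitary equivalence classes of unital injective $*$-homomorphisms $C(Y)\to\mathcal Q$. A class is zero exactly when its members lift to unital $*$-homomorphisms [4]. There is an exact sequence [2]
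$$
0\to \operatorname{Ext}^1_{\mathbb Z}(K^0(Y),\mathbb Z)\to\mathcal Ext(Y)\to\operatorname{Hom}(K^1(Y),\mathbb Z)\to0 .
$$

**1.2.** A countable abelian group $G$ with $\operatorname{Ext}^1_{\mathbb Z}(G,\mathbb Z)=0$ is free (Stein's theorem). The group $H^0(Y)=C(Y,\mathbb Z)$ is free. See [10].

**1.3.** On compacta, $K$-theory and Čech cohomology with countable coefficients are countable. They take inverse limits to direct limits and have Mayer–Vietoris sequences for closed covers. The determinant $K^1(Y)\to H^1(Y)$ is onto. The first Chern class, which depends only on the class in $K^0(Y)$, identifies $H^2(Y)$ with the group of line bundles, or of principal circle bundles. If $\dim Y\le2$, then $K^1(Y)\cong H^1(Y)$ and $K^0(Y)\cong H^0(Y)\oplus H^2(Y)$.

**1.4.** We have $\dim X\le n$ exactly when every map from a closed subset of $X$ to $S^n$ extends over $X$ [11]. For $n\geq1$, we write $\dim_{\mathbb Z}X\le n$ if $H^n(X)\to H^n(A)$ is onto for every closed $A$. Equivalently, $H^m(X,A)=0$ for all closed $A$ and all $m>n$. Always $\dim_{\mathbb Z}X\le\dim X$, and equality holds if $\dim X<\infty$ (Alexandroff's theorem) [7].

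**1.5.** If $K$ is a finite complex of dimension at most $2n-2$, then $[K,S^n]$ is the stable cohomotopy group $\pi_s^n(K)$ (Freudenthal's theorem). The stable stem $\pi_4^s$ is zero [14].

**1.6.** Suppose that $K^*(Y)$ is torsionfree. Then an essential extension of $C(Y)$ by $\mathcal K$ whose index map $K^1(Y)\to\mathbb Z$ vanishes is quasidiagonal. This is a case of [13, Corollary 2.7]. It rests on the identification, due to Brown [2], Salinas [12] and Schochet [13], of the quasidiagonal classes with the group of pure extensions $\operatorname{Pext}^1_{\mathbb Z}(K^0(Y),\mathbb Z)$.

Our main result is the following.

**Theorem 2.5.** *For a compactum $X$ the following are equivalent.*

1. *$X$ is liftable.*
2. *$\mathcal Ext(Y)=0$ for every nonempty closed $Y\subseteq X$.*
3. *$H^2(Y)=0$ and $\operatorname{Hom}(H^1(Y),\mathbb Z)=0$ for every closed $Y\subseteq X$.*
4. *$\dim X\le2$, $H^2(X)=0$, $\operatorname{Hom}(H^1(X),\mathbb Z)=0$, and $\operatorname{Hom}(H^2(X,A),\mathbb Z)=0$ for every closed $A\subseteq X$.*

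The equivalence of (1) and (2) is routine, and the case $\dim X\le1$ is not new. The substance lies in the bound on dimension and in its sharpness.

The paper is arranged as follows.

Section 2 contains the proof of Theorem 2.5. Its main step is Theorem 2.4: a compactum all of whose closed subsets have $H^2=0$ has dimension at most two. We also show there that $(*)$ is the correct criterion for subsets of $\mathbb R^3$.

In Section 3 we construct a liftable continuum of dimension two.

Section 4 shows that the bound on dimension is due to pure extensions.

Section 5 applies Theorem 2.4 to cell-like maps.

Throughout, a *compactum* is a compact metrizable space and $\dim$ is covering dimension. Cohomology is Čech cohomology, with integer coefficients unless others are shown.

## 2. Liftable Spaces

We first pass from homomorphisms to extensions.

**Proposition 2.1.** *A compactum $X$ is liftable if and only if $\mathcal Ext(Y)=0$ for every nonempty closed $Y\subseteq X$.*

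*Proof.* Suppose that these groups vanish, and let $\varphi:C(X)\to\mathcal Q$ be nonzero. Lift $\varphi(1)$ to a projection, necessarily of infinite rank. After compressing to its range we may assume that $\varphi$ is unital. Then $\varphi$ is restriction to some closed set $Y$ followed by a unital injection $C(Y)\to\mathcal Q$. The injection lifts by 1.1, and so does $\varphi$.

Conversely, let $X$ be liftable and let $\tau:C(Y)\to\mathcal Q$ be a unital injection. Lift $f\mapsto\tau(f|_Y)$ to a representation $\rho$ of $C(X)$ with spectral measure $E$. The projection $1-\rho(1)$ has finite rank, and $\rho(f)$ is compact whenever $f|_Y=0$. Therefore $E$ is concentrated off $Y$ on a finite or infinite sequence of points $x_j$. These have finite multiplicity and accumulate only at $Y$.

Choose $y_j\in Y$ nearest to $x_j$, choose any $y\in Y$, and put
$$
\rho'(f)=\int_Y f\,dE+\sum_j f(y_j)E(\{x_j\})+f(y)(1-\rho(1)).
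$$
This is a unital representation of $C(Y)$. For $f\in C(X)$, uniform continuity shows that $\rho'(f|_Y)-\rho(f)$ is compact. Thus $\rho'$ lifts $\tau$. ∎

The next lemma is the classical device of passing to a minimal set that carries a cohomology class.

**Lemma 2.2.** *Let $h^*$ be $K$-theory or Čech cohomology with any coefficients. Suppose that $u\in h^j(Y)$ is nonzero and vanishes on every point of the compactum $Y$. Then there are closed sets $Z_0\subseteq Z\subseteq Y$ and a homomorphism*
$$
\partial:h^{j-1}(Z_0)\to h^j(Z)
$$
*such that $u|_Z$ is nonzero and lies in the image of $\partial$.*

*Proof.* By continuity and Zorn's lemma there is a minimal closed set $Z$ with $u|_Z\ne0$. It has at least two points, so it is the union of two proper closed subsets $Z_1$ and $Z_2$. The class $u$ vanishes on each of these. Take $Z_0=Z_1\cap Z_2$ and let $\partial$ be the Mayer–Vietoris boundary. ∎

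**Proposition 2.3.** *Suppose that $\mathcal Ext(Y)=0$ for every nonempty closed $Y\subseteq X$. Then $H^2(Y)=0$ and $\operatorname{Hom}(H^1(Y),\mathbb Z)=0$ for every closed $Y\subseteq X$.*

*Proof.* By 1.1 and 1.2, for every closed $Y$ the group $K^0(Y)$ is free and $\operatorname{Hom}(K^1(Y),\mathbb Z)=0$. Since $H^1(Y)$ is a quotient of $K^1(Y)$, the second assertion follows.

Let $L$ be a line bundle on $Y$, and suppose that $u=[L]-1\in K^0(Y)$ is nonzero. Choose $Z$, $Z_0$ and $\partial$ as in Lemma 2.2. As $K^0(Z)$ is free, some homomorphism $\lambda:K^0(Z)\to\mathbb Z$ has $\lambda(u|_Z)\neq0$. Then $\lambda\partial$ is a nonzero homomorphism $K^1(Z_0)\to\mathbb Z$, which is impossible.

Hence $[L]=1$, and so $c_1(L)=0$. By 1.3, $H^2(Y)=0$. ∎

We come to the main step. The hypothesis allows maps into $S^2$ to be lifted through the Hopf map, and a fourfold product of such maps is then stably trivial.

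**Theorem 2.4.** *Let $X$ be a compactum such that $H^2(Y)=0$ for every closed $Y\subseteq X$. Then $\dim X\le2$.*

*Proof.* Clearly $\dim_{\mathbb Z}X\le2$. By 1.4 it suffices to show that $\dim X\le11$.

*Step 1: a finite model.* Put
$$
C=\{x\in\mathbb R^3:1\le|x|\le2\},\qquad M=S^3\times[1,2].
$$
Define $q:M\to C$ by $q(z,t)=t\,h(z)$, where $h:S^3\to S^2$ is the Hopf map. Thus $q$ is a principal circle bundle. Fix $b\in C$ with $|b|=3/2$, and put
$$
W=M^4,\qquad F=q\times q\times q\times q:W\to C^4\subseteq\mathbb R^{12},\qquad p=(b,b,b,b).
$$
The space $W$ is a compact $16$-manifold. Its boundary $\partial W$ is the inverse image under $F$ of the frontier of $C^4$. In particular $p\notin F(\partial W)$.

We claim that there is a map
$$
F':W\to\mathbb R^{12}\setminus\{p\}\qquad\text{with}\qquad F'|_{\partial W}=F|_{\partial W}.
$$
The target is homotopy equivalent to $S^{11}$, and $16\le2\cdot11-2$. By 1.5 and the homotopy extension property, $F'$ exists provided that the class of $F|_{\partial W}$ has coboundary zero in the exact sequence
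$$
\pi_s^{11}(W)\to\pi_s^{11}(\partial W)\to\pi_s^{12}(W,\partial W).
$$
That coboundary is the pullback by $F$ of a generator of $\pi_s^{12}(\mathbb R^{12},\mathbb R^{12}\setminus\{p\})$. Up to sign it is therefore the external product $\theta\times\theta\times\theta\times\theta$, where
$$
\theta\in\pi_s^3(M,\partial M)
$$
is the pullback by $q$ of a generator of $\pi_s^3(\mathbb R^3,\mathbb R^3\setminus\{b\})$.

The quotient $M/\partial M$ is stably equivalent to $S^4\vee S^1$, and $\pi_s^3(S^1)=0$ in reduced cohomotopy. Hence $\theta=a\iota$, where $a\in\pi_1^s$ and $\iota\in\pi_s^4(M,\partial M)$ is the collapse onto the top cell. Consequently
$$
\theta\times\theta\times\theta\times\theta=\pm a^4(\iota\times\iota\times\iota\times\iota)=0,
$$
because $a^4\in\pi_4^s=0$. This proves the claim.

*Step 2: extension of maps.* Let $S\subseteq\mathbb R^{12}$ be the sphere of radius $10$ about the origin. The set $C^4$ lies strictly inside $S$. Let $A\subseteq X$ be closed and let $g:A\to S$ be a map. Extend $g$ to a map $f:X\to\mathbb R^{12}$ and put
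$$
Y=f^{-1}(C^4).
$$
This closed set is disjoint from $A$.

Since $H^2(Y)=0$, every principal circle bundle over $Y$ is trivial. Each of the four components $Y\to C$ of $f|_Y$ therefore lifts through $q$. We obtain $\tilde f:Y\to W$ with $F\tilde f=f|_Y$. Define
$$
f'=F'\tilde f\ \text{ on }Y,\qquad f'=f\ \text{ on }\overline{X\setminus Y}.
$$
If $y$ lies in both closed sets, then $f(y)$ is on the frontier of $C^4$. So $\tilde f(y)\in\partial W$, and the two formulas agree.

Thus $f'$ is continuous, omits $p$, and equals $g$ on $A$. Radial projection from $p$ onto $S$ turns $f'$ into an extension $X\to S$ of $g$. By 1.4, $\dim X\le11$. ∎

We can now prove the main result.

**Theorem 2.5.** *For a compactum $X$, conditions* (1)–(4) *stated in Section 1 are equivalent.*

*Proof.* Proposition 2.1 gives (1)⇔(2), and Proposition 2.3 gives (2)⇒(3). Under either (3) or (4) we have $H^2(X)=0$. So for each closed $Y$ there is an exact sequence
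$$
H^1(X)\to H^1(Y)\to H^2(X,Y)\to0. \tag{2.6}
$$

Assume (3). Theorem 2.4 gives $\dim X\le2$. By (2.6), $H^2(X,Y)$ is a quotient of $H^1(Y)$, so it has no nonzero homomorphism to $\mathbb Z$. This proves (4).

Assume (4), and let $Y$ be closed. By 1.4, $H^2(Y)$ is a quotient of $H^2(X)=0$. By (2.6), $\operatorname{Hom}(H^1(Y),\mathbb Z)=0$. Since $\dim Y\le2$, facts 1.2 and 1.3 show that $K^0(Y)$ is free and that $\operatorname{Hom}(K^1(Y),\mathbb Z)=0$. Then $\mathcal Ext(Y)=0$ by 1.1, which proves (2). ∎

**Corollary 2.7.** *A compactum $X\subseteq\mathbb R^3$ is liftable if and only if it satisfies $(*)$.*

*Proof.* If $\dim X\le1$, condition (4) reduces to $(*)$. We must therefore exclude a liftable $X$ of dimension two.

Write $H_c^2(U)=H^2(X,X\setminus U)$ for open $U\subseteq X$. By 1.4, some such group is nonzero. Since $H_c^3$ vanishes on open subsets of $X$, the Mayer–Vietoris map
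$$
H_c^2(U_1)\oplus H_c^2(U_2)\to H_c^2(U_1\cup U_2)
$$
is onto. Moreover, $H_c^2$ commutes with increasing unions. Hence $H_c^2(X\cap V)\ne0$ for some open ball $V\subseteq\mathbb R^3$. Alexander duality gives
$$
H_c^2(X\cap V)\cong H_1(V,V\setminus X)\cong\widetilde H_0(V\setminus X).
$$
The last group is free, which contradicts (4). ∎

**Remark 2.8.** A liftable space contains no circle, by (3). A locally connected continuum without circles is a dendrite, and dendrites satisfy $(*)$. So the liftable locally connected continua are exactly the dendrites, and the example of the next section cannot be locally connected.

## 3. A Liftable Continuum of Dimension Two

Our examples are inverse limits in which cohomology classes are killed one at a time. This method goes back to Pontryagin and is used systematically in [7]. We isolate the bookkeeping first.

**Lemma 3.1.** *Suppose given a class of compacta and a class of admissible maps between them, with the following property. For each $P$ in the class, each closed $L\subseteq P$, each prime $\ell$ and each $c\in H^1(L;\mathbb Z/\ell)$, there is an admissible map $g:P'\to P$ such that $c$ pulls back to zero on $g^{-1}(L)$.*

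*Then each $P_0$ in the class begins an inverse sequence of admissible maps whose limit $X$ satisfies*
$$
H^1(Y;\mathbb Z/\ell)=0\qquad\text{for all closed }Y\subseteq X\text{ and all primes }\ell. \tag{3.2}
$$

*Proof.* Once $P_i$ has been constructed, choose a countable family of closed subsets that contains a neighborhood basis for every closed subset of $P_i$. There are countably many triples $(L,\ell,c)$ with $L$ in this family. By a diagonal enumeration, assign each triple to a stage $j\ge i$, with at most one triple at each stage. At that stage choose $P_{j+1}\to P_j$ so as to kill the pullback of $c$.

Let $Y\subseteq X$ be closed. By continuity, a class in $H^1(Y;\mathbb Z/\ell)$ comes from the image of $Y$ in some $P_i$. By continuity again, it comes from a member $L$ of the chosen family containing that image. It is therefore zero. ∎

**Theorem 3.3.** *There is a liftable continuum of dimension two. It may be chosen so that every closed subset $Y$ has $H^2(Y)=0$ and $H^1(Y)$ divisible.*

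*Proof.* Use the class of compact connected oriented surfaces with nonempty boundary. The admissible maps are the orientation-preserving finite branched coverings with branch points in the interior.

We check the hypothesis of Lemma 3.1. Given $(P,L,\ell,c)$, continuity allows us to enlarge $L$ to a subcomplex of a triangulation of $P$. Let $B$ be the set of barycenters of the triangles not contained in $L$. The space $P\setminus B$ deformation retracts onto the union of $L$ and the $1$-skeleton. A cocycle representing $c$ extends to this union by assigning zero to the additional edges. Hence $c$ extends to $P\setminus B$.

The extended class defines a principal $\mathbb Z/\ell$-covering of $P\setminus B$, and it pulls back to zero on the total space. Fill in the punctures and let $P'$ be a component of the result. Then $P'\to P$ is a branched covering, so $P'$ has nonempty boundary. It kills $c$, as required.

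Apply Lemma 3.1 with $P_0$ a disk. The limit $X$ is a continuum of dimension at most two. Since $H^2(P_i)=0$ for every $i$, we have $H^2(X)=0$. Hence $H^2(Y)=0$ for all closed $Y$, by 1.4. By (3.2) and the coefficient sequence, $H^1(Y)$ is divisible. Theorem 2.5 shows that $X$ is liftable.

Let $A\subseteq X$ be the inverse image of $\partial P_0$. Then
$$
H^2(X,A)=\varinjlim H^2(P_i,\partial P_i).
$$
Each group on the right is $\mathbb Z$, and each connecting map is multiplication by a positive degree. The limit is nonzero, so $\dim X=2$. ∎

**Remark 3.4.** The liftable compacta thus have dimensions $0$, $1$ and $2$, and no others. The example embeds in $\mathbb R^5$, as does every two-dimensional compactum [11]. By Corollary 2.7 it does not embed in $\mathbb R^3$. We have not decided whether there is an example in $\mathbb R^4$.

## 4. Purity and Dimension

The proof of Proposition 2.3 used the freeness of $K^0(Y)$. Torsionfreeness would not have sufficed, and the difference is measured by $\operatorname{Pext}^1_{\mathbb Z}(K^0(Y),\mathbb Z)$. We now show that no bound on dimension survives if that group is ignored.

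**Theorem 4.1.** *For each $n\in\{1,2,\dots,\infty\}$ there is a compactum $X_n$ of dimension $n$ with the following property. For every nonempty closed $Y\subseteq X_n$, every essential extension of $C(Y)$ by $\mathcal K$ is quasidiagonal. If $n\ge3$, then some of these extensions are nontrivial.*

*Proof.* Suppose first that $n$ is finite. We apply Lemma 3.1 to the class of all compacta. The admissible maps are the orbit maps of actions of cyclic groups of prime order.

Given $(P,L,\ell,c)$, extend $c$ to a closed neighborhood $N$ of $L$, and let $E\to N$ be the corresponding principal $\mathbb Z/\ell$-covering. Form $P'$ from the disjoint union of $E$ and $\overline{P\setminus N}$ by identifying each point of $E$ over the frontier of $N$ with its image. The group $\mathbb Z/\ell$ acts on the compactum $P'$ with orbit space $P$. The class $c$ vanishes on the inverse image of $L$.

Start with an $n$-ball $P_0$ and call the limit $X_n$. The fibers of $X_n\to P_0$ are inverse limits of finite sets. Hence $\dim X_n\le n$, by Hurewicz's theorem on maps with zero-dimensional fibers [11]. Orbit maps of finite group actions are injective on the rational cohomology of invariant pairs, by the transfer [1, Chapter III]. So $H^n(P_0,\partial P_0;\mathbb Q)$ survives to the limit, and $\dim X_n=n$.

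By (3.2), Lemma 2.2 and induction on $j$, we have $H^j(Y;\mathbb Z/\ell)=0$ for all closed $Y$, all primes $\ell$ and all $j\ge1$. The coefficient sequences now show that $H^j(Y)$ is a rational vector space for $j\ge1$. For $j=1$ we also use the fact that $H^1(Y)$ is always torsionfree.

The Atiyah–Hirzebruch spectral sequence of $Y$ has finitely many nonzero columns. The column $H^0(Y)$ survives and splits off. It follows that $K^1(Y)$ and the kernel of the rank map $K^0(Y)\to H^0(Y)$ are rational vector spaces. Thus $K^*(Y)$ is torsionfree and every homomorphism $K^1(Y)\to\mathbb Z$ is zero. Quasidiagonality follows from 1.6.

For $n=\infty$, take the one-point compactification of the disjoint union of the spaces $X_n$. The $K$-theory of a closed subset is a direct sum of the groups just considered and at most one copy of $K^*(\mathrm{point})$. So 1.6 applies again.

Finally, Theorem 2.5 shows that $X_n$ is not liftable when $n\ge3$. Hence $\mathcal Ext(Y)\ne0$ for some closed $Y\subseteq X_n$. ∎

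## 5. Cell-Like Maps

Theorem 2.4 has a consequence that does not involve operators. Combined with Edwards's resolution theorem (see [7]), the example of Dydak and Walsh [8] gives a cell-like map from a two-dimensional compactum onto an infinite-dimensional one. R. J. Daverman and Dranishnikov [5] showed that a strong asphericity hypothesis on the domain prevents this. We show that finite generation of $H^2$ does so as well.

**Theorem 5.1.** *Let $X$ be a compactum with $\dim_{\mathbb Z}X\le2$ and $H^2(X)$ finitely generated. Then $\dim X\le2$.*

*Proof.* Each class in $H^2(X)$ vanishes on a neighborhood of any given point. By finite generation, each point has a closed neighborhood $N$ for which $H^2(X)\to H^2(N)$ is zero. For closed $Y\subseteq N$, the map $H^2(X)\to H^2(Y)$ is then both zero and onto. Theorem 2.4 gives $\dim N\le2$. Finitely many such sets cover $X$, so $\dim X\le2$ by the sum theorem [11]. ∎

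**Corollary 5.2.** *Let $f:Z\to X$ be a surjection of compacta whose fibers have the Čech cohomology of a point. Suppose that $\dim Z\le2$ and that $H^2(Z)$ is finitely generated. Then $\dim X\le2$. In particular, a cell-like map cannot raise the dimension of a two-dimensional compact ANR.*

*Proof.* The Vietoris–Begle theorem gives natural isomorphisms $H^2(Y)\cong H^2(f^{-1}(Y))$ for closed $Y\subseteq X$. Hence $H^2(X)$ is finitely generated and, by 1.4 applied to $Z$, it maps onto every $H^2(Y)$. Apply Theorem 5.1. The last assertion follows because a compact ANR has finitely generated cohomology. ∎

## References

1. G. E. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.
2. L. G. Brown, The universal coefficient theorem for Ext and quasidiagonality, in *Operator Algebras and Group Representations I*, Pitman, 1984, 60–64.
3. L. G. Brown, R. G. Douglas and P. A. Fillmore, Unitary equivalence modulo the compact operators and extensions of $C^*$-algebras, Lecture Notes in Math. 345, Springer, 1973, 58–128.
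4. L. G. Brown, R. G. Douglas and P. A. Fillmore, Extensions of $C^*$-algebras and $K$-homology, *Ann. of Math.* 105 (1977), 265–324.
5. R. J. Daverman and A. N. Dranishnikov, Cell-like maps and aspherical compacta, *Illinois J. Math.* 40 (1996).
6. A. N. Dranishnikov, On a problem of P. S. Aleksandrov, *Mat. Sb.* 135 (1988).
7. A. N. Dranishnikov, Cohomological dimension theory of compact metric spaces, *Topology Atlas Invited Contributions* 6 (2001).
8. J. Dydak and J. J. Walsh, Infinite-dimensional compacta having cohomological dimension two: an application of the Sullivan conjecture, *Topology* 32 (1993), 93–104.
9. D. Enders and T. Shulman, Almost commuting matrices, cohomology, and dimension, *Ann. Sci. Éc. Norm. Supér.* 56 (2023).
10. L. Fuchs, *Infinite Abelian Groups*, Vols. I and II, Academic Press, 1970 and 1973.
11. W. Hurewicz and H. Wallman, *Dimension Theory*, Princeton University Press, 1941.
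12. N. Salinas, Relative quasidiagonality and $KK$-theory, *Houston J. Math.* 18 (1992), 97–116.
13. C. L. Schochet, The fine structure of the Kasparov groups III: relative quasidiagonality, arXiv preprint, July 2001.
14. H. Toda, *Composition Methods in Homotopy Groups of Spheres*, Princeton University Press, 1962.
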